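\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ind}{ind}

\title{The sharp exponent in the pyjama problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider coverings of the plane by rotations about the origin of the pyjama stripe, the set of complex numbers whose real part is within $\eps$ of an integer. We show that $\eps^{-1}\exp(O((\log 1/\eps)^{2/3}))$ rotations suffice. At least $1/(2\eps)$ are needed, so the least number is $\eps^{-1+o(1)}$. This answers a question of Green and replaces the triple exponential bound of Kravitz and Leng. The proof uses lattice points on circles whose radii are products of many split primes, together with factors from narrow sectors, which change the residue class of a lattice point while hardly changing its direction.
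\end{abstract}

\maketitle

\section{Introduction}

Let $0<\eps<1/2$, and let $\|t\|$ denote the distance from $t\in\R$ to the nearest integer. The \emph{pyjama stripe}
\[
E_\eps=\{z\in\C:\|\re z\|\le\eps\}
\]
consists of vertical strips of width $2\eps$, one around each integer. Iosevich, Kolountzakis and Matolcsi \cite{IKM} asked whether finitely many rotations of $E_\eps$ about the origin cover the plane. The basic result in the subject is the theorem of Manners \cite{Man} that they do, for every $\eps$. Write $N(\eps)$ for the least number of rotations required.

Manners' proof gives no bound for $N(\eps)$. Estimating it, and in particular deciding whether it is bounded by a power of $1/\eps$, is Problem 41 in Green's list \cite{Gr}. Each rotated stripe has density $2\eps$, so
\begin{equation}\label{eq:lower}
N(\eps)\ge \frac1{2\eps}.
\end{equation}
The best upper bound known to us is that of Kravitz and Leng \cite{KL},
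\[
N(\eps)\le \exp\exp\exp\big(\eps^{-O(1)}\big).
\]
Our purpose is to show that the exponent in \eqref{eq:lower} is the true one.

\subsection{Description of the problem}
We call a complex number of modulus one a \emph{rotation}. We say that $\theta$ \emph{covers} $z$ if $\|\re(\theta z)\|\le\eps$, and that a set $\Theta$ covers $z$ if one of its elements does. Then $N(\eps)$ is the least size of a set of rotations covering every $z\in\C$. Note that $\zeta\Theta$ covers $z$ exactly when $\Theta$ covers $\zeta z$.

The natural rotations to try are $\alpha/\bar\alpha$ with $\alpha\in\Z[i]$. A finite set of these lies in $D^{-1}\Z[i]$ for some odd integer $D$, and so corresponds to a set of lattice points on the circle of radius $D$. Whether $z$ is covered then depends only on $z$ modulo $D\Z[i]$. Up to an error $\eps$ there are about $(D/\eps)^2$ points to consider, and one expects a given rotation to cover a given point with probability about $2\eps$. This suggests that $\eps^{-1}\log (D/\eps)$ rotations might be enough, provided the circle has that many lattice points.

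There are, however, points of small finite order which no such rotation covers. Let $p\equiv3\pmod 4$ be a prime with $p<1/\eps$ and $p\nmid D$, and let $z=Du/p$, where $u\in\Z[i]$ and $|u|^2$ is a quadratic non-residue modulo $p$. Then $\re(\theta z)$ is a non-integral multiple of $1/p$ for every rotation $\theta\in D^{-1}\Z[i]$. There are $\eps^{-1+o(1)}$ such primes, which is too many to deal with one at a time.

\subsection{Results}
Our main result is as follows.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for all sufficiently small $\eps>0$,
\[
N(\eps)\le \eps^{-1}\exp\big(C(\log 1/\eps)^{2/3}\big).
\]
\end{theorem}

Together with \eqref{eq:lower} this determines the exponent.

\begin{corollary}
As $\eps\to0$ we have $N(\eps)=\eps^{-1+o(1)}$.
\end{corollary}

The rotations are found by random choices and are not given explicitly. We do not decide whether $\eps N(\eps)$ is bounded.

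\subsection{Discussion}
Malikiosis, Matolcsi and Ruzsa \cite{MMR} showed that there is no periodic covering when $\eps<1/3$, and that a finite covering exists when $\eps=1/5$. Manners \cite{Man} treated all $\eps$ by proving an analogue of Furstenberg's $\times2,\times3$ theorem for two fixed rational rotations. He removed the obstruction coming from points of finite order by writing a rational number as a sum of two rotations, and we use this device in Section~\ref{sec:denominators}. Kravitz and Leng \cite{KL} made the argument effective by means of the entropy methods of Bourgain, Lindenstrauss, Michel and Venkatesh \cite{BLMV}.

We let the number of generating rotations grow with $1/\eps$. The idea is taken from the work of Kurlberg, Lester and Rosenzweig \cite{KLR} on superscars for point scatterers. They multiply an integer by a product of many split primes whose Gaussian factors lie in narrow sectors. This greatly increases the number of lattice points on the corresponding circle, while the radius grows modestly and the directions of the points hardly move. The circles so constructed then dominate their spectral equation. We need none of their theorems, but both features of the construction are essential here. The abundance of lattice points drives Proposition~\ref{prop:count}. The narrow sectors allow us, in Proposition~\ref{prop:torsion}, to vary the residue class of a rotation independently of its direction.

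Several other ingredients are known in other settings. Lemma~\ref{lem:exceptional} is a finite form of Host's argument \cite{Host}, in which one translates by points of finite order and applies Parseval's identity. Lemma~\ref{lem:sample} is the usual sampling argument for nets (cf.\ \cite{HW}). The equidistribution of random subproducts in Lemma~\ref{lem:narrow} goes back to Erd\H os and R\'enyi \cite{ER}. The exponential sums in the appendix are estimated by the classical methods of Kloosterman and Sali\'e.

\subsection{Outline of the proof}
In Section~\ref{sec:count} we show that the points which are badly distributed under a certain family of rotations lie in few cells modulo a high power of $2+i$. A circle whose radius is a product of many small split primes has more lattice points than there are such cells. So for a given $z$, either many rotations cover $z$, or two rotates of $z$ fall in the same cell. In the second case $z$ is close to a point of finite order. The rotations involved are far too numerous, but they have a common denominator whose logarithm is only $O((\log1/\eps)^4)$. Hence a random sample of $\eps^{-1}(\log 1/\eps)^{O(1)}$ of them does equally well.

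In Section~\ref{sec:denominators} we show that, at a small cost, the order of the nearby point can be taken coprime to any prescribed smooth integer. In particular it has no small prime factors. In Section~\ref{sec:torsion} we cover $z$ in two situations: when this order is large, and when all its prime factors are inert in an auxiliary quintic field from which we draw further rotations.

Passing to the quintic field may bring new primes into the order. In Section~\ref{sec:proof} we show that if it does, then some rotate of $z$ has substantially larger order than $z$. This can happen only a few times before the order becomes large, which completes the proof.

\subsection{Notation}
Throughout, $\eps$ is sufficiently small and implied constants are absolute unless stated otherwise. We put
\[
L=\log(1/\eps),\qquad y=\exp(L^{2/3}),\qquad \varpi=2+i,\qquad e(t)=e^{2\pi it}.
\]
The number of distinct prime factors of $q$ is $\omega(q)$. The \emph{order} of $v\in\Q(i)$ is the least positive integer $q$ with $qv\in\Z[i]$. Random variables in the statements of our results take finitely many values, except where a continuous distribution is specified.

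The \emph{random subproduct} of $\gamma_1,\dots,\gamma_s$ is $\prod_r\gamma_r^{b_r}$, where the $b_r$ are independent and uniform in $\{0,1\}$. If $\gamma_r=\alpha_r/\bar\alpha_r$ with $\alpha_r\in\Z[i]$, then every subproduct lies in $D^{-1}\Z[i]$, where $D=\prod_r|\alpha_r|^2$.

\section{Counting estimates}\label{sec:count}

In this section we cover every point which is not close to a point of finite order.

\begin{proposition}\label{prop:count}
There are positive integers $n,Q$ with $\log Q\asymp L^2$ and $|\varpi^n|\ge Q^{120}$, and a set $\Theta^*$ of $O(\eps^{-1}L^4)$ rotations, with the following property. Every $z\in\C$ not covered by $\Theta^*$ can be written as
\[
z=\frac{\varpi^nu}{q}+w,\qquad u\in\Z[i],\quad q\in\Z,\quad 1\le q\le Q,\quad |w|\le Q.
\]
\end{proposition}

The integers $n$ and $Q$ keep this meaning for the rest of the paper. Note that $Q$ exceeds any fixed power of $1/\eps$.

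\subsection{Preliminary lemmas}
The first lemma reduces a large family of rotations to a small one.

\begin{lemma}\label{lem:sample}
Let $1\le \ell\le5$, $\lambda_1,\dots,\lambda_\ell\in\C$, $A\ge1$ and $0<c\le1$. Let $\theta$ be a random rotation, all of whose values have the form $\sum_ja_j\lambda_j$ with $a_j\in\Z[i]$ and $|a_j|\le A$. Then there is a set of $O(c^{-1}\eps^{-1}\log(A/\eps))$ rotations which covers every $z$ satisfying
\begin{equation}\label{eq:likely}
\Prob\big(\|\re(\theta z)\|\le\eps/2\big)\ge c\eps .
\end{equation}
\end{lemma}

\begin{proof}
Partition $(\C/\Z[i])^\ell$ into $M\ll(A/\eps)^{10}$ cubes of diameter at most $\eps/(10A)$. If $(\lambda_jz)_j$ and $(\lambda_jz')_j$ lie in the same cube, then $\|\re(\theta z)-\re(\theta z')\|\le\eps/2$ for every value of $\theta$. For each cube, choose if possible one point $z'$ which satisfies \eqref{eq:likely} and has $(\lambda_jz')_j$ in that cube.

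Take $S$ independent samples of $\theta$. The probability that, for some chosen $z'$, no sample has $\|\re(\theta z')\|\le\eps/2$ is at most $M\exp(-c\eps S)$. This is less than $1$ once $S>(c\eps)^{-1}\log M$.
\end{proof}

We will verify \eqref{eq:likely} by the next lemma.

\begin{lemma}\label{lem:ET}
Let $X$ be a random variable in $\R/\Z$ with $|\E\, e(kX)|\le\eps^3$ for $1\le k\le\eps^{-2}$. Then $\Prob(\|X\|\le\eps/4)\ge\eps/4$.
\end{lemma}

\begin{proof}
The Erd\H os--Tur\'an inequality \cite[Ch.~1]{Mo} states that for every interval $I\subset\R/\Z$ and integer $H\ge1$,
\[
\big|\Prob(X\in I)-|I|\big|\ll \frac1H+\sum_{k\le H}\frac{|\E\,e(kX)|}{k}.
\]
With $H=\lfloor\eps^{-2}\rfloor$ the right-hand side is $O(\eps^2)$.
\end{proof}

We next construct rotations which are well spread modulo $\varpi^m$.

\begin{lemma}\label{lem:spread}
For every $m\ge1$ there are a positive integer $D_0$ with $\log D_0\ll m^2$, and a random rotation $\theta_0\in D_0^{-1}\Z[i]$, such that
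\[
\Prob\big(D_0\theta_0\equiv b\ (\mathrm{mod}\ \varpi^m)\big)\le3\cdot5^{-m}\qquad\text{for all }b\in\Z[i].
\]
\end{lemma}

\begin{proof}
We have $\Z[i]/\varpi^m\cong\Z/5^m$, and $2$ is a primitive root modulo $5^m$. Let $s$ be least with $2^s\ge4\cdot5^{m-1}$. For $0\le r<s$ choose $\alpha_r\in\Z[i]$ with
\[
|\alpha_r|\le5^m,\qquad \alpha_r\equiv2^{2^r}\pmod{\varpi^m},\qquad\alpha_r\equiv1\pmod{\bar\varpi^m}.
\]
Then $\alpha_r/\bar\alpha_r\equiv2^{2^r}\pmod{\varpi^m}$, and $D_0=\prod_r|\alpha_r|^2$ is coprime to $5$. Let $\theta_0$ be the random subproduct of the $\alpha_r/\bar\alpha_r$. It is congruent to $2^k$ with $k$ uniform in $[0,2^s)$, so each residue class has probability at most $2/(4\cdot 5^{m-1})$.
\end{proof}

Put $\sigma=10^{-4}$ and $K=\lceil4/\eps\rceil$. Let $m$ be least with $5^{\sigma m}\ge6\eps^{-10}$, and take $D_0,\theta_0$ from Lemma~\ref{lem:spread}. Since $m\asymp L$ and $\log(KD_0)\ll L^2$, we can choose an integer $J\asymp L$ such that $n=mJ$ satisfies
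\begin{equation}\label{eq:n}
5^{\sigma n}\ge4K^2D_0^2 .
\end{equation}
Write $\rho=\bar\varpi/\varpi$, and $\Omega_j=D_0\varpi^{mj}\Z[i]$ for $0\le j\le J$.

We say that $z\in K^{-1}\Z[i]$ is \emph{biased at level $j$}, where $1\le j\le J$, if
\[
\big|\E\, e\big(k\re(\rho^{mj}\theta_0z)\big)\big|>\eps^3\qquad\text{for some }1\le k\le\eps^{-2}.
\]
This depends only on $z$ modulo $\Omega_j$. We call a class in $K^{-1}\Z[i]/\Omega_J$ \emph{exceptional} if it is biased at no fewer than $(1-\sigma)J$ levels.

\begin{lemma}\label{lem:exceptional}
There are at most $\frac14 5^{3\sigma n}$ exceptional classes.
\end{lemma}

\begin{proof}
Fix $j$ and a class $z$ modulo $\Omega_{j-1}$. It splits into the $5^m$ classes
\[
z_a=z+D_0\varpi^{m(j-1)}a\pmod{\Omega_j},\qquad a\in\Z[i]/\varpi^m .
\]
With $b=D_0\theta_0$ we have $\rho^{mj}\theta_0z_a=\rho^{mj}\theta_0z+\bar\varpi^{mj}ba/\varpi^m$. Let $b'$ be an independent copy of $b$. By orthogonality of characters and Lemma~\ref{lem:spread},
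\[
\sum_a\big|\E\,e\big(k\re(\rho^{mj}\theta_0z_a)\big)\big|^2\le5^m\,\Prob\big(kb\equiv kb'\ (\mathrm{mod}\ \varpi^m)\big)\le3k .
\]
Here we used that, given $b'$, the congruence confines $b$ to at most $k$ classes modulo $\varpi^m$. Summing over $k\le\eps^{-2}$, we see that at most $3\eps^{-10}$ of the $z_a$ are biased at level $j$.

To specify an exceptional class, choose the set of levels at which it is biased, then its class modulo $\Omega_0$, and then its successive lifts. The number of choices is at most
\[
2^J\cdot K^2D_0^2\cdot(3\eps^{-10})^J\cdot5^{\sigma mJ}\le K^2D_0^2\,5^{2\sigma n}.
\]
The lemma follows from \eqref{eq:n}.
\end{proof}

\subsection{The proof of Proposition~\ref{prop:count}}
Let $k$ be least with $k^k\ge5^{3\sigma n}$, so that $k^k\le5^{4\sigma n}$ and $k\ll n/\log n$. The first $k^2$ primes congruent to $1$ modulo $4$ are at most $k^3$. Fix one Gaussian prime above each of them. Let $\Theta_1$ consist of the rotations $\alpha/\bar\alpha$, where $\alpha$ is a product of $k$ distinct such Gaussian primes. By unique factorization,
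\[
|\Theta_1|=\binom{k^2}{k}\ge5^{3\sigma n}.
\]
Each $\alpha$ satisfies $|\alpha|^2\le k^{3k}\le5^{12\sigma n}$. Moreover $\Theta_1\subset D_1^{-1}\Z[i]$, where $D_1$ is the product of the $k^2$ primes, and $\log D_1\ll k^2\log k\ll L^4$.

Consider the random rotation $\theta=\theta_1\rho^{mj}\theta_0$, where $\theta_1\in\Theta_1$ and $j\in\{1,\dots,J\}$ are uniform, and the three choices are independent. It lies in $D^{-1}\Z[i]$ with $D=5^nD_0D_1$, and $\log D\ll L^4$. Let $\Theta^*$ be given by Lemma~\ref{lem:sample} with $\ell=1$, $\lambda_1=1/D$, $A=D$ and $c=\sigma/8$. Put $Q=\lfloor5^{n/240}\rfloor$. Then $|\Theta^*|\ll\eps^{-1}L^4$, $\log Q\asymp L^2$ and $|\varpi^n|\ge Q^{120}$.

Let $z\in\C$. For each $\theta_1\in\Theta_1$ choose $z(\theta_1)\in K^{-1}\Z[i]$ within $\eps/4$ of $\theta_1z$. Suppose first that these points are distinct modulo $\Omega_J$. By Lemma~\ref{lem:exceptional}, at least three quarters of them are not exceptional, and so are unbiased at more than $\sigma J$ levels. If $z(\theta_1)$ is unbiased at level $j$, then Lemma~\ref{lem:ET} gives $\|\re(\rho^{mj}\theta_0\theta_1z)\|\le\eps/2$ with probability at least $\eps/4$. Thus \eqref{eq:likely} holds with $c=\sigma/8$, and $\Theta^*$ covers $z$.

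Therefore, if $z$ is not covered, there are distinct $\alpha/\bar\alpha,\ \alpha'/\bar\alpha'\in\Theta_1$ with
\[
\frac{\beta}{\bar\alpha\bar\alpha'}\,z=\varpi^nu'+w',\qquad\beta=\alpha\bar\alpha'-\alpha'\bar\alpha\ne0,\quad u'\in\Z[i],\quad|w'|\le1 .
\]
Solving for $z$ gives the required form, with $q=|\beta|^2\le4\cdot5^{24\sigma n}\le Q$ and $|w|\le|\alpha\alpha'|\le Q$.
\qed

\section{Clearing denominators}\label{sec:denominators}

Proposition~\ref{prop:count} concerns only the point $z$ and the prime $\varpi$. We now extend it to other multiples of $z$ and to other primes.

\begin{proposition}\label{prop:clear}
Let $\lambda\in\C$ with $|\lambda|\le Q$, and let $D\ge2$ be an integer with no prime factor exceeding $Q^{110}$. There is a set of $O(\eps^{-1}L^6\log D)$ rotations such that every $z$ not covered by it satisfies
\[
\lambda z=v+w,\qquad v\in\frac Dq\,\Z[i],\qquad|w|\le2Q^2,
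\]
where $q$ is the order of $v$, $q\le Q^2$ and $(q,D)=1$.
\end{proposition}

\begin{proof}
Let $g=\lceil\log_2Q^2\rceil+1$. Choose integers $1=d_0,d_1,\dots,d_r=D^g$ such that each ratio $d_{j+1}/d_j$ is prime. Then $r\ll L^2\log D$. Each number $\lambda/(Qd_j)$ has modulus at most $1$, so it is a sum $\zeta_j+\zeta_j'$ of two rotations. We take the union of the sets $\zeta_j\Theta^*$ and $\zeta_j'\Theta^*$ for $0\le j\le r$.

Suppose that $z$ is not covered. Apply Proposition~\ref{prop:count} to $\zeta_jz$ and to $\zeta_j'z$, and add the results. This gives
\[
\frac{\lambda z}{Qd_j}=v_j+w_j,\qquad v_j\in\frac{\varpi^n}{q_j}\Z[i],\quad 1\le q_j\le Q^2,\quad|w_j|\le2Q .
\]
With $p=d_{j+1}/d_j$ we have $v_j-pv_{j+1}=pw_{j+1}-w_j$. The left-hand side is either zero or of modulus at least $Q^{116}$. The right-hand side has modulus at most $2Q(Q^{110}+1)$. Hence $v_j=pv_{j+1}$ for all $j$, and so $v_0=D^gv_r$.

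Put $v=Qv_0$ and $w=Qw_0$. Since $q_r\le Q^2$, we can write $q_r=q'q''$ with $q'\mid D^{g-1}$ and $(q'',D)=1$. Then $v=Du/q''$ for some $u\in\Z[i]$. The order $q$ of $v$ divides $q''$, and $qu/q''\in\Z[i]$ because $(q'',D)=1$. This proves the proposition.
\end{proof}

\section{Estimates for points near torsion points}\label{sec:torsion}

Let $f\in\Z[X]$ be monic and irreducible of degree $\ell\in\{1,5\}$, with coefficients at most $\eps^{-22}$ in absolute value. Fix a real root $x=x_f$ and put $\OO=\OO_f=\Z[i][x]$. Since $\ell$ is odd, $f$ is irreducible over $\Q(i)$. So $\OO$ is free over $\Z[i]$ with basis $1,x,\dots,x^{\ell-1}$, and \emph{coordinates} always refer to this basis. For $f=X$ we have $\OO=\Z[i]$. Complex conjugation preserves $\OO$, and we write
\[
G_q=\{\theta\in\OO/q\OO:\theta\bar\theta=1\}.
\]
We call $q$ \emph{inert for $f$} if $q$ is odd and $f$ is irreducible modulo every prime dividing $q$. When $\ell=1$ every odd $q$ is inert.

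The main result of this section is the following.

\begin{proposition}\label{prop:torsion}
There is a positive integer $D_f$, with $\log D_f\ll L^4$ and no prime factor exceeding $Q^{110}$, and a set $\Theta_f$ of $O(\eps^{-1}L^4)$ rotations, with the following property. Suppose that
\[
x^jz=v_j+w_j,\qquad v_j\in\frac{D_f}{q}\Z[i],\qquad|w_j|\le2Q^2\qquad(0\le j<\ell),
\]
where $q$ is the least common multiple of the orders of the $v_j$. Suppose that $q\le Q^2$, that $q$ is coprime to $D_f$ and inert for $f$, and that all its prime factors exceed $y$. If $\ell=1$, suppose also that $q\ge\eps^{-20}$. Then $\Theta_f$ covers $z$.
\end{proposition}

We use a product of two independent random rotations. The first is built from factors in a very narrow sector. It is equidistributed in residue classes but is almost constant as a complex number.

\begin{lemma}\label{lem:narrow}
There is a positive integer $D'$, with $\log D'\ll L^4$ and no prime factor exceeding $Q^{110}$, and a random rotation $\theta'\in D'^{-1}\OO$, such that:
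\begin{enumerate}
\item every coordinate of $\theta'-1$ has modulus at most $Q^{-5}$;
\item for every $q\le Q^2$ which is coprime to $D'$ and inert for $f$,
\[
\sum_{g\in G_q}\Big|\Prob\big(\theta'\equiv g\ (\mathrm{mod}\ q)\big)-\frac1{|G_q|}\Big|\le Q^{-3}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s=\lceil70\log Q\rceil$. For $1\le r\le s$ put $\alpha_r=Q^{10}+\beta_r$, where the real and imaginary parts of the coordinates of the $\beta_r\in\OO$ are chosen independently and uniformly from $\{1,\dots,Q^3\}$. Put $\gamma_r=\alpha_r/\bar\alpha_r$.

The matrices of multiplication by $\beta_r$ and $\bar\beta_r$ have norm at most $Q^3\eps^{-O(1)}\le Q^{7/2}$. So multiplication by $\gamma_r$ has matrix $I+O(Q^{-13/2})$, and every subproduct of the $\gamma_r$ satisfies (1). The index $\ind(\alpha_r)=[\OO:\alpha_r\OO]=[\OO:\bar\alpha_r\OO]$ is at most $(2Q^{10})^{10}$, and it belongs to both $\alpha_r\OO$ and $\bar\alpha_r\OO$. Let $D'=\prod_r\ind(\alpha_r)$, and let $\theta'$ be the random subproduct of the $\gamma_r$. Then $D'$ has the stated properties and $\theta'\in D'^{-1}\OO$.

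It remains to choose the $\alpha_r$ so that (2) holds. Let $q\le Q^2$ be inert for $f$, and let $\chi$ be a non-trivial character of $G_q$. If $(q,D')=1$, then each $\alpha_r$ is a unit modulo $q$, and the mean of $\chi(\theta')$ over the subproducts is
\[
\mu(q,\chi)=\prod_{r\le s}\frac{1+\chi(\gamma_r)}2 .
\]
Each class of $\alpha_r$ modulo $q$ has probability at most $\frac43q^{-2\ell}$. If $\alpha$ is a uniformly random unit modulo $q$, then $\alpha/\bar\alpha$ is uniform in $G_q$ by Lemma~\ref{lem:circle}(1), and so $|1+\chi(\alpha/\bar\alpha)|^2/4$ has mean $1/2$. Averaging over the $\alpha_r$, we obtain
\[
\E\sum_{\substack{q\le Q^2,\ q\text{ inert}\\(q,D')=1}}\ \sum_{\chi\ne1}|\mu(q,\chi)|^2\le Q^{2}\cdot Q^{20}\cdot(2/3)^s\le Q^{-6}.
\]
Fix $\alpha_1,\dots,\alpha_s$ for which the double sum is at most $Q^{-6}$. Then (2) follows from the Cauchy--Schwarz inequality and Parseval's identity on $G_q$.
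\end{proof}

The second rotation is equidistributed in direction.

\begin{lemma}\label{lem:angle}
There is a positive integer $D''$, with $\log D''\ll L^4$ and no prime factor exceeding $Q^{110}$, and a random rotation $\gamma\in D''^{-1}\Z[i]$, such that $|\gamma-\gamma^*|\le Q^{-3}$ for some random variable $\gamma^*$ which is uniformly distributed on the unit circle.
\end{lemma}

\begin{proof}
Let $s$ be least with $2^s\ge Q^4$. For $1\le r\le s$ let $\alpha_r$ be a Gaussian integer nearest to $Q^5e(2^{-r-1})$, so that $\alpha_r/\bar\alpha_r=e(2^{-r})+O(Q^{-5})$. Let $b_1,b_2,\dots$ be independent and uniform in $\{0,1\}$. Take
\[
\gamma=\prod_{r\le s}(\alpha_r/\bar\alpha_r)^{b_r},\qquad\gamma^*=e\Big(\sum_{r\ge1}b_r2^{-r}\Big),\qquad D''=\prod_{r\le s}|\alpha_r|^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:torsion}]
Let $D_f=D'D''$ and $\theta=\gamma\theta'$, with $(\gamma,\gamma^*)$ independent of $\theta'$. Then $\theta\in D_f^{-1}\OO$, and its coordinates have modulus at most $2$. Let $\Theta_f$ be given by Lemma~\ref{lem:sample}, applied to the numbers $x^j/D_f$ with $A=2D_f$ and $c=1/100$. We must verify \eqref{eq:likely}.

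For $\lambda=\sum_jc_jx^j\in D_f^{-1}\OO$ we have
\[
\lambda z=V(\lambda)+W(\lambda),\qquad V(\lambda)=\sum_jc_jv_j\in q^{-1}\Z[i],\qquad W(\lambda)=\sum_jc_jw_j .
\]
Put $\psi(\lambda)=e(\re V(\lambda))$. This is trivial on $qD_f^{-1}\OO$. As $(q,D_f)=1$, it depends only on $\lambda$ modulo $q$, and defines an additive character of $\OO/q\OO$. The character $\psi^k$ is trivial exactly when $kv_j\in\Z[i]$ for all $j$. Hence $\psi$ has order $q$.

Let $U=\re V(\theta)\in q^{-1}\Z/\Z$. By Lemma~\ref{lem:narrow}(1), $W(\theta)=\gamma W(\theta')=\gamma w_0+O(Q^{-3})$. It therefore suffices to show that
\begin{equation}\label{eq:goal}
\Prob\big(\|U+\re(\gamma w_0)\|\le\eps/4\big)\ge\eps/100 .
\end{equation}
Condition on $(\gamma,\gamma^*)$. Since $\gamma$ reduces to an element of $G_q$, the product $\gamma\theta'$ also satisfies Lemma~\ref{lem:narrow}(2). So Lemma~\ref{lem:circle}(2) gives
\begin{equation}\label{eq:fourier}
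\big|\E\,e(kU)\big|\le3^{\omega(d)}d^{-\ell/4}+Q^{-3},\qquad d=\frac q{(q,k)} .
\end{equation}

Suppose that $\ell=1$. For $1\le k\le\eps^{-2}$ we have $d\ge\eps^{-18}$. Also $3^{\omega(d)}\le d^{1/20}$, because the prime factors of $d$ exceed $y$. So \eqref{eq:fourier} is at most $\eps^3$, and \eqref{eq:goal} follows from Lemma~\ref{lem:ET}.

Now suppose that $\ell=5$. Since $\omega(q)\ll L^2$,
\[
\sum_{d\mid q,\ d>1}3^{\omega(d)}d^{-1/4}\le(1+4y^{-1/4})^{\omega(q)}-1\le\frac14 .
\]
At most $d$ residues $k$ modulo $q$ give rise to a given $d$ in \eqref{eq:fourier}. By Fourier inversion, still conditionally on $(\gamma,\gamma^*)$,
\begin{equation}\label{eq:uniform}
\Prob(U=a/q)\ge\frac3{4q}-Q^{-3}\ge\frac1{2q}\qquad\text{for every }a\in\Z/q\Z .
\end{equation}
If $q\ge12/\eps$, then at least $\eps q/3$ values of $a$ satisfy $\|a/q+\re(\gamma w_0)\|\le\eps/4$, and \eqref{eq:goal} follows.

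If $q<12/\eps$, put $\delta=q\eps/24<1/2$. For any $R\ge0$, the set of $t\in[-1,1]$ with $\|Rt\|\le\delta$ has measure at least $2\delta$. The real part of a uniformly random rotation has density at least $1/\pi$ on $[-1,1]$. Taking $R=q|w_0|$, we find that $\|q\re(\gamma^*w_0)\|\le\delta$ with probability at least $2\delta/\pi$. On this event $\re(\gamma w_0)$ is within $\eps/24+2/Q\le\eps/4$ of $q^{-1}\Z$. By \eqref{eq:uniform}, the probability in \eqref{eq:goal} is at least
\[
\frac{2\delta}\pi\cdot\frac1{2q}=\frac\eps{24\pi}\ge\frac{\eps}{100}.\qedhere
\]
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{Rotations associated to quintic fields}
Put
\[
h=\Big\lceil\frac{20L}{\log y}\Big\rceil\asymp L^{1/3},\qquad T=\lceil6\log Q\rceil\asymp L^2 .
\]
Note that $T<y$.

\begin{lemma}\label{lem:family}
There is a set $\mathcal F$ of $O(6^hL)$ monic irreducible quintics in $\Z[X]$, with coefficients at most $\eps^{-22}$ in absolute value, with the following property. Every $q<\eps^{-20}$ all of whose prime factors exceed $y$ is inert for some $f\in\mathcal F$.
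\end{lemma}

\begin{proof}
Choose a monic quintic with its other coefficients independent and uniform in $[1,\eps^{-22}]\cap\Z$. Each of the $q^5$ possible reductions modulo $q$ has probability at least $\frac12q^{-5}$. There are $(p^5-p)/5\ge p^5/6$ monic irreducible quintics modulo $p$, and $\omega(q)\le h$. So $q$ is inert for the chosen polynomial with probability at least $\frac126^{-h}$.

With $\lceil42\cdot6^hL\rceil$ independent choices, a given $q$ fails for all of them with probability at most $\eps^{21}$. Hence some list works for all $q$. A reducible polynomial is of no use for any $q>1$, so we discard these. At least one polynomial remains, and it serves for $q=1$.
\end{proof}

For $f\in\mathcal F$ and $1\le t\le T$ define the rotation
\[
\xi_{f,t}=\frac{x_f+t+i}{x_f+t-i}.
\]
The next lemma says that one of these rotations detects the full order of a point on the module $\OO_f$.

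\begin{lemma}\label{lem:detect}
Let $f\in\mathcal F$, and let $D$ be divisible by $|f(i-t)|^2$ for all $1\le t\le T$. Then each $\xi_{f,t}$ lies in $D^{-1}\OO_f$ and has coordinates of modulus at most $Q$.

Moreover, let $\tau:D^{-1}\OO_f\to\Q(i)/\Z[i]$ be $\Z[i]$-linear, and let $q$ be the least positive integer with $q\tau=0$. Suppose that $q\le Q^{10}$, that $(q,D)=1$, and that all prime factors of $q$ exceed $y$. Then $\tau(\xi_{f,t})$ has order $q$ for some $t$.
\end{lemma}

\begin{proof}
Write $x=x_f$ and
\[
\frac{f(X)-f(Y)}{X-Y}=\sum_{j=0}^4c_j(Y)X^j ,
\]
where $c_j\in\Z[Y]$ is monic of degree $4-j$. With $\eta=i-t$ we have $f(\eta)\ne0$ and $\xi_{f,t}=1+2i/(x-\eta)$. Therefore
\begin{equation}\label{eq:xi}
f(\eta)\,\xi_{f,t}=f(\eta)-2i\sum_{j=0}^4c_j(\eta)x^j .
\end{equation}
This gives the first assertion.

Let $p$ be a prime dividing $q$. Then $(q/p)\tau$ is a non-zero $\Z[i]$-linear map into $p^{-1}\Z[i]/\Z[i]\cong\Z[i]/p$. This ring is a product of fields. Projecting to a suitable factor $\mathbb F$, we obtain a non-zero $\Z[i]$-linear map $\Lambda:D^{-1}\OO_f\to\mathbb F$. Since $p\nmid D$, some $\Lambda(x^j)$ is non-zero. The polynomials $f,c_0,\dots,c_4$ are monic of distinct degrees, so
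\[
P(Y)=\Lambda(1)f(Y)-2i\sum_{j=0}^4\Lambda(x^j)c_j(Y)\in\mathbb F[Y]
\]
is non-zero and has degree at most $5$.

If the order of $\tau(\xi_{f,t})$ divides $q/p$, then $\Lambda(\xi_{f,t})=0$, and $P(i-t)=0$ by \eqref{eq:xi}. As $T<y<p$, this holds for at most five values of $t$. Finally $5\omega(q)\le50\log Q/\log y<T$. So there is a $t$ which is excluded by no $p$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Let $\mathcal Z$ be the set of products of at most $h$ of the rotations $\xi_{f,t}$, with repetitions allowed and including the empty product. Let
\[
\mathcal V=\{\zeta x_f^j:\zeta\in\mathcal Z,\ f\in\mathcal F,\ 0\le j\le4\}.
\]
Then $\mathcal Z\subset\mathcal V$, every element of $\mathcal V$ has modulus at most $Q$, and
\[
|\mathcal V|\le5|\mathcal F|\,(1+|\mathcal F|T)^h\le\exp(O(L^{2/3})).
\]
Let $D$ be the product of the following integers:
\begin{itemize}
\item the least power of $2$ exceeding $Q^{16}$;
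\item all primes $p\le y$;
\item the $D_f$ of Proposition~\ref{prop:torsion}, for $f\in\mathcal F\cup\{X\}$;
\item the $|f(i-t)|^2$, for $f\in\mathcal F$ and $1\le t\le T$.
\end{itemize}
No prime factor of $D$ exceeds $Q^{110}$, and $\log D\ll y+|\mathcal F|L^4\le\exp(O(L^{2/3}))$.

Let $\Theta$ be the union of two families of sets. The first consists of the sets given by Proposition~\ref{prop:clear} for the integer $D^2$ and each $\lambda\in\mathcal V$. The second consists of the sets $\zeta\Theta_f$ with $\zeta\in\mathcal Z$ and $f\in\mathcal F\cup\{X\}$. Then
\[
|\Theta|\le\eps^{-1}\exp(O(L^{2/3})).
\]
Suppose, for a contradiction, that $\Theta$ does not cover some $z\in\C$. For each $\lambda\in\mathcal V$, Proposition~\ref{prop:clear} gives
\begin{equation}\label{eq:decomp}
\lambda z=v(\lambda)+w(\lambda),\qquad v(\lambda)\in\frac{D^2}{q(\lambda)}\Z[i],\qquad|w(\lambda)|\le2Q^2 .
\end{equation}
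Here $q(\lambda)\le Q^2$ is the order of $v(\lambda)$ and is coprime to $D$. In particular all its prime factors exceed $y$.

If $q(\zeta)\ge\eps^{-20}$ for some $\zeta\in\mathcal Z$, then Proposition~\ref{prop:torsion} with $f=X$ shows that $\Theta_X$ covers $\zeta z$. Hence
\begin{equation}\label{eq:small}
q(\zeta)<\eps^{-20}\qquad\text{for all }\zeta\in\mathcal Z .
\end{equation}
Start from $\zeta=1$, and replace $\zeta$ by $\xi_{f,t}\zeta$ whenever there are $f,t$ with $q(\xi_{f,t}\zeta)>y\,q(\zeta)$. Since $y^h\ge\eps^{-20}$, \eqref{eq:small} shows that we cannot make $h$ such replacements. We thus reach a product $\zeta$ of fewer than $h$ factors with
\begin{equation}\label{eq:maximal}
q(\xi_{f,t}\zeta)\le y\,q(\zeta)\qquad\text{for all }f\in\mathcal F,\ 1\le t\le T .
\end{equation}

By Lemma~\ref{lem:family}, choose $f\in\mathcal F$ for which $q(\zeta)$ is inert, and write $x=x_f$. Let $q\le Q^{10}$ be the least common multiple of the $q(\zeta x^j)$ for $0\le j\le4$. We claim that $q=q(\zeta)$.

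For $\lambda=\sum_jc_jx^j\in D^{-1}\OO_f$ put
\[
V(\lambda)=\sum_jc_jv(\zeta x^j)\in\frac Dq\Z[i],\qquad W(\lambda)=\sum_jc_jw(\zeta x^j),
\]
so that $\lambda\zeta z=V(\lambda)+W(\lambda)$. The least positive integer which annihilates $\tau=V\bmod\Z[i]$ is $q$. By Lemma~\ref{lem:detect} there is a $\xi=\xi_{f,t}$ such that $V(\xi)$ has order $q$. Comparison with \eqref{eq:decomp} for $\xi\zeta\in\mathcal Z$ gives
\[
V(\xi)-v(\xi\zeta)=w(\xi\zeta)-W(\xi).
\]
The left-hand side lies in $\frac{D}{q\,q(\xi\zeta)}\Z[i]$, so it is either zero or of modulus at least $Q^4$. The right-hand side has modulus at most $2Q^2+10Q^3$. Hence $V(\xi)=v(\xi\zeta)$, and so $q(\xi\zeta)=q$.

Now $q(\zeta)$ divides $q$, and all prime factors of $q$ exceed $y$. If $q\neq q(\zeta)$ we would have $q(\xi\zeta)>y\,q(\zeta)$, contrary to \eqref{eq:maximal}. This proves the claim.

It follows that $q\le Q^2$ and that $q$ is inert for $f$. Thus $\zeta z$ satisfies the hypotheses of Proposition~\ref{prop:torsion}, with $v_j=v(\zeta x^j)$ and $w_j=w(\zeta x^j)$. So $\zeta\Theta_f\subset\Theta$ covers $z$. This contradiction completes the proof.
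\qed

\appendix
\section{Arithmetic on the circle modulo $q$}

Here we prove the facts about $G_q$ which were used in Section~\ref{sec:torsion}. The notation is that of that section.

\begin{lemma}\label{lem:circle}
Let $q$ be inert for $f$.
\begin{enumerate}
\item The homomorphism $\alpha\mapsto\alpha/\bar\alpha$ maps $(\OO/q\OO)^\times$ onto $G_q$.
\item If $\psi$ is an additive character of $\OO/q\OO$ of order $d$, then
\[
\frac1{|G_q|}\Big|\sum_{\theta\in G_q}\psi(\theta)\Big|\le3^{\omega(d)}d^{-\ell/4}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By the Chinese remainder theorem we may assume that $q=p^a$. Then $\OO/q\OO=R\oplus iR$, where $R=(\Z/p^a)[X]/(f)$ is a local ring with maximal ideal $pR$ and residue field of size $F=p^\ell$. The group $G_q$ is the set of $u+iv$ with $u^2+v^2=1$. This conic is non-singular modulo $p$. So $|G_p|=F\pm1$, and Hensel's lemma shows that for $1\le b\le a$ the reduction $G_{p^a}\to G_{p^b}$ is onto and
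\begin{equation}\label{eq:size}
|G_{p^b}|=F^{b-1}|G_p|\ge\tfrac23F^b .
\end{equation}

Let $\theta=u+iv\in G_q$. Both $\alpha=1+\theta$ and $\alpha=i(1-\theta)$ satisfy $\theta\bar\alpha=\alpha$. The corresponding values of $\alpha\bar\alpha$ are $2+2u$ and $2-2u$. Their sum is $4$, so one of them is a unit of $R$. This proves (1).

In (2) the case $d=1$ is trivial. Since the reduction maps are onto, we may otherwise assume that $d=q=p^a$. Write $G=G_q$ and $S(\psi)=\sum_{\theta\in G}\psi(\theta)$. We must show that $|S(\psi)|\le3F^{-a/4}|G|$.

Suppose that $a=1$. Let $r(c)$ be the number of ways of writing $c$ as an ordered sum of two elements of $G$. If $\theta$ and $c-\theta$ lie in $G$, then $c\bar\theta+\bar c\theta=c\bar c$. For $c\ne0$ this is the equation of a line, so $r(c)\le2$. As $r(0)=|G|$, summing over all additive characters gives
\[
\sum_{\psi'}|S(\psi')|^4=F^2\sum_cr(c)^2\le3F^2|G|^2 .
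\]
If $\theta=u+iv\in G$ and $\theta\ne1$, then $(\theta-1)(\bar\theta-1)=2-2u\ne0$, so $\theta-1$ is a unit. Therefore the $|G|$ characters $\lambda\mapsto\psi(\theta\lambda)$ with $\theta\in G$ are distinct. They all have the same sum $S(\psi)$. By \eqref{eq:size},
\[
\big(|S(\psi)|/|G|\big)^4\le3F^2/|G|^3\le81/F,
\]
as required.

Now suppose that $a\ge2$, and put $b=\lfloor a/2\rfloor$. Fix a character $\psi_0$ of $R$ which is non-trivial on the unique minimal ideal $p^{a-1}R$. Every character of $R$ has the form $t\mapsto\psi_0(At)$ with $A\in R$. So $\psi(u+iv)=\psi_0(Au+Bv)$, and at least one of $A,B$ is a unit because $\psi$ has order $p^a$. For $t\in R$ we have $1+ip^{a-b}t\in G$, and
\[
\psi\big(\theta(1+ip^{a-b}t)\big)=\psi(\theta)\,\psi_0\big(p^{a-b}t(Bu-Av)\big).
\]
Averaging over $t$, we see that only those $\theta$ with $Bu\equiv Av\pmod{p^b}$ contribute to $S(\psi)$.

If $B$ is a unit, this condition and $u^2+v^2=1$ give $u\equiv(A/B)v$ and $(1+A^2/B^2)v^2\equiv1\pmod{p^b}$. These congruences have at most two solutions, since $p$ is odd. The case in which $A$ is a unit is symmetric. By \eqref{eq:size},
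\[
|S(\psi)|/|G|\le2/|G_{p^b}|\le3F^{-b}\le3F^{-a/4}.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{BLMV} J. Bourgain, E. Lindenstrauss, P. Michel and A. Venkatesh, \emph{Some effective results for $\times a\times b$}, Ergodic Theory Dynam. Systems 29 (2009), 1705--1722.

\bibitem{ER} P. Erd\H os and A. R\'enyi, \emph{Probabilistic methods in group theory}, J. Analyse Math. 14 (1965), 127--138.

\bibitem{Gr} B. Green, \emph{100 open problems}, manuscript.

\bibitem{HW} D. Haussler and E. Welzl, \emph{$\varepsilon$-nets and simplex range queries}, Discrete Comput. Geom. 2 (1987), 127--151.

\bibitem{Host} B. Host, \emph{Nombres normaux, entropie, translations}, Israel J. Math. 91 (1995), 419--428.

\bibitem{IKM} A. Iosevich, M. N. Kolountzakis and M. Matolcsi, \emph{Covering the plane by rotations of a lattice arrangement of disks}, in Complex and Harmonic Analysis, DEStech Publications, 2007.

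\bibitem{KL} N. Kravitz and J. Leng, \emph{Quantitative pyjama}, preprint, 2025.

\bibitem{KLR} P. Kurlberg, S. Lester and L. Rosenzweig, \emph{Superscars for arithmetic point scatterers II}, arXiv preprint, October 2019.

\bibitem{MMR} R. D. Malikiosis, M. Matolcsi and I. Z. Ruzsa, \emph{A note on the pyjama problem}, European J. Combin. 34 (2013), 1071--1077.

\bibitem{Man} F. Manners, \emph{A solution to the pyjama problem}, Invent. Math. 202 (2015), 239--270.

\bibitem{Mo} H. L. Montgomery, \emph{Ten Lectures on the Interface between Analytic Number Theory and Harmonic Analysis}, CBMS Regional Conference Series in Mathematics 84, American Mathematical Society, 1994.

\end{thebibliography}

\end{document}
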